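\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\Const}{C_\#}
\newcommand{\const}{c_\#}
\DeclareMathOperator{\li}{li}
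\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sinai billiards and dynamical zeta functions]{Sinai Billiards and Dynamical Zeta Functions\\ (A gap for almost every table, none for the generic one)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every Sinai billiard on the two-torus, the Ruelle zeta function has no zeros or poles in a strip to the left of the topological entropy, and that the periodic orbits are counted with an exponentially small relative error. Both properties fail for a table which is generic in the sense of Baire. The horizon may be finite or infinite.
\end{abstract}
\maketitle

\section{The problem}

For a contact Anosov flow satisfying a bunching and a homogeneity condition, \cite[Theorem 1]{GLPe}, which corrects \cite[Theorem 2.4]{GLP}, provides $\delta>0$ such that
\begin{equation}\label{eq:gap}
\zeta \text{ is analytic in } \{\Re(z)\geq h-\delta\}\text{, except for a simple pole at } z=h.
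\end{equation}
Here $\zeta$ is the Ruelle zeta function and $h$ the topological entropy. The main reason to want such a gap is to count the prime periodic orbits. If $\pi(T)$ is the number of those with length at most $T$, one expects that, for some $\delta>0$,
\begin{equation}\label{eq:count}
\pi(T)=\li(e^{hT})+\cO(e^{(h-\delta)T}),\qquad \li(y)=\int_2^y\frac{du}{\ln u}.
\end{equation}
Both statements are known for negatively curved surfaces \cite{Do1, PS}, open planar billiards \cite{St1} and smooth mixing Anosov flows in dimension three \cite{TZ}. The preprint \cite{St2} treats all contact Anosov flows.

The other classical hyperbolic contact flow is the Sinai billiard, which has singularities. If the horizon is finite, the Liouville measure always mixes exponentially \cite{BDL}. But \eqref{eq:gap} concerns the measure of maximal entropy. For finite horizon, that measure is constructed in \cite{BD, CD} for the collision map and, under a sparse recurrence condition, in \cite{BCD} for the flow. Lower bounds on the number of periodic points are given in \cite{Ch1, LM, BD}. In \cite[Section 1.1]{BD}, Baladi and Demers propose a prime orbit theorem for the flow as a goal, and doubt that exponential mixing holds for the measure of maximal entropy without further assumptions. We know of no table for which \eqref{eq:gap} or \eqref{eq:count} has been proved or disproved. We show that both outcomes occur densely: one is typical for measure, the other for category.

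\section{Result}

We first fix some notation. Let $k_0\geq 1$ and $3\leq r\leq\infty$. Let $\bS$ be the disjoint union of $k_0$ copies of $\bR/2\pi\bZ$, and $\bn(\vt)=(\cos\vt,\sin\vt)$. A function $p\in\cC^r(\bS)$ with $R:=p+p''>0$ is the support function of convex bodies $B_1,\dots,B_{k_0}$. The boundary point with outer normal $\bn(\vt)$ is $p\bn+p'\bn'$, and $R$ is the radius of curvature there. We call $p$ a \emph{table} if the \emph{obstacles} $B_i+\omega$, $\omega\in\bZ^2$, are pairwise disjoint. The tables form an open set $\cT\subset\cC^r(\bS)$, hence a Baire space.

Let $\phi_t$ be the billiard flow outside the obstacles in $\bR^2/\bZ^2$. It is continuous, once incoming and outgoing vectors are identified, and we set $h=h_{\text{top}}(\phi_1)$. A periodic orbit is \emph{regular} if it has collisions and none of them is tangential. With $\gamma$ ranging over the prime regular periodic orbits, and $\ell(\gamma)$ denoting the length, let
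\[
\zeta(z)=\prod_\gamma\big(1-e^{-z\ell(\gamma)}\big)^{-1}\;;\qquad \pi(T)=\#\{\gamma\;:\;\ell(\gamma)\leq T\}.
\]

To give a meaning to ``almost every'' we use a random function. Fix a smooth $\chi:\bR\to[0,1]$, equal to one on $[-1,1]$ and supported in $(-2,2)$. For $g\geq1$, let $\{\vt_{g,i}\}_i$ be a maximal $2^{-g}$-separated subset of $\bS$ and $\chi_{g,i}(\vt)=\chi(2^g(\vt-\vt_{g,i}))$. Fix any amplitude $\mathsf a\in(0,1]$ and set
\begin{equation}\label{eq:random}
\mathsf f=\mathsf a\sum_{g\geq1}2^{-g^2}\sum_i\xi_{g,i}\,\chi_{g,i},
\end{equation}
where the $\xi_{g,i}$ are independent and uniform in $[0,1]$. The law of $\mathsf f$ has compact support in $\cC^\infty(\bS)$.

\begin{thm}\label{thm:main}
Let $k_0\geq 1$ and $3\leq r\leq\infty$.
\begin{enumerate}[\rm(a)]
\item For every table, $\zeta$ extends meromorphically and without zeros to a half plane $\{\Re(z)>\sigma\}$, $\sigma<h$. It has a simple pole at $h$, and \eqref{eq:gap} holds for some $\delta>0$ if and only if \eqref{eq:count} does.
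\item For every $p\in\cC^r(\bS)$, almost surely, if $p+\mathsf f$ is a table then it satisfies \eqref{eq:gap} and \eqref{eq:count} for some $\delta>0$.
\item For every table in a residual subset of $\cT$, $\zeta$ has poles $z_j$ with $\Re(z_j)\to h$ and $|\Im(z_j)|\to\infty$, and
\[
\limsup_{T\to\infty}\frac1T\ln\big|\pi(T)-\li(e^{hT})\big|=h.
\]
\end{enumerate}
\end{thm}

Thus the tables with a gap are prevalent in the sense of \cite{HSY}, and in particular dense, yet they form a meagre set. The same is true within the open set of tables with finite horizon. The theorem does not decide any given table, such as one with circular obstacles.

\begin{rem}
The obstruction in {\rm(c)} comes from almost tangential periodic orbits. Their Lyapunov exponents are huge, so a trajectory which follows one of them for a short time forgets its past. Lengths then become almost additive, as for the locally constant roofs of \cite{Ru1, Po}, although the flow is contact. In particular, {\rm(b)} cannot follow from non-integrability alone, which is the mechanism of \cite{Do1, GLP}. We obtain the cancellations from the randomness instead. Perturbations of the roof function are used for related purposes, without singularities, in \cite{Do2, Ts}. Here the symbolic dynamics itself changes with the table.
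\end{rem}

The remaining sections prove Theorem \ref{thm:main}. Sections \ref{sec:strings}--\ref{sec:coding} code all but exponentially few periodic orbits by a full shift. Sections \ref{sec:zeta}, \ref{sec:random} and \ref{sec:generic} deal with (a), (b) and (c), respectively. We use two classical facts, valid for finite and infinite horizon, see \cite{Si, Ch2} and \cite[Chapters 5 and 6]{CM}.
\begin{itemize}
\item[(B1)] The Liouville measure is ergodic and has positive entropy.
\item[(B2)] For the collision map, the local stable manifolds which meet a given unstable curve cover a set of positive Liouville measure. The same holds with time reversed.
\end{itemize}
We write $z=a+ib$. The positive constants $\Const,\const$ may change from line to line, and depend on the table and on the objects already fixed.

\section{Strings}\label{sec:strings}

Let $\tmin$ be the least distance between two obstacles and $D$ their largest diameter. A \emph{word} with $n$ letters is a sequence of obstacles $w=(O_0,\dots,O_n)$, $O_j\neq O_{j+1}$, up to translation by $\bZ^2$. Its $j$-th \emph{letter} is $(O_j,O_{j+1})$, and the \emph{size} of this letter is the distance between the two obstacles. There are $\cO(1+t^2)$ letters of size at most $t$.

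Given points $x_j\in O_j$, write $x_{j+1}-x_j=\tau_jv_j$ with $\tau_j>0$, $|v_j|=1$, and set $\nu_j=v_j-v_{j-1}$, $\lambda_j=|\nu_j|$. The polygon $(x_j)$ is a \emph{string} with \emph{code} $w$ if
\[
\langle\nu_j,x_j-y\rangle\geq0\quad\text{for all }y\in O_j,\ 0<j<n .
\]
So either $\lambda_j=0$ and the polygon goes straight through $x_j$, or it is reflected at a boundary point $\vt_j\in\bS$ and $\nu_j=\lambda_j\bn(\vt_j)$. A string is allowed to cross obstacles. Limits of strings are strings. By convexity, the strings are exactly the polygons of least length with given code and endpoints. Hence the lengths of two strings with the same code differ by at most the sum of the distances between their endpoints. Let $\ell(w)$ be the least length of a string with code $w$. For concatenations we have
\begin{equation}\label{eq:add}
0\leq\ell(uw)-\ell(u)-\ell(w)\leq D .
\end{equation}

The \emph{flight} $[x_j,x_{j+1}]$ is \emph{clear} if it meets the obstacles only at its endpoints, and there transversally. Its \emph{clearance} is then the least among $1$, its two angles with the boundary, and its distance from the other obstacles. A string with all flights clear is a billiard trajectory without tangencies. We call it \emph{regular}, and its code \emph{admissible}.

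Take two strings with the same code. Denote the second by primes and differences by $\Delta$, and set
\[
Q_j^-=\langle\Delta x_j,\Delta v_{j-1}\rangle\;;\quad Q_j^+=\langle\Delta x_j,\Delta v_j\rangle\;;\quad E_j=|\Delta v_j|^2+\lambda_j|\Delta x_j|^2 .
\]
Then $|Q_j^\pm|\leq 2D$ and\footnote{This is a finite form of the usual monotonicity of dispersing wave fronts. The inequality holds because $\langle\bn(\vt_j),x_j-y\rangle\geq\const|x_j-y|^2$ for $y\in O_j$.}
\begin{equation}\label{eq:Q}
\begin{split}
&Q_{j+1}^--Q_j^+=\tfrac12(\tau_j+\tau_j')|\Delta v_j|^2\\
&Q_j^+-Q_j^-=\langle \Delta x_j,\nu_j-\nu_j'\rangle\geq\const(\lambda_j+\lambda_j')|\Delta x_j|^2 .
\end{split}
\end{equation}

\begin{lem}\label{lem:compare}
The following hold, with constants locally uniform in the table.
\begin{enumerate}[\rm(i)]
\item $|\Delta v_0|^2+\sum_{0<j<n}E_j\leq\Const(|\Delta x_0|+|\Delta x_n|)$.
\item If the common code has $N$ letters on each side of $j$, then $E_j\leq\Const N^{-1/2}$.
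\item If $\lambda_i\geq\eta>0$ for $k$ interior indices $i$ on each side of $j$, then $E_j\leq\Const\theta_\eta^k$, where $\theta_\eta<1$.
\item Suppose that the flights $j-1,j,j+1$ of the first string are clear, and that flight $j$ has clearance at least $\eta$. If $E_{j-1}+E_j+E_{j+1}\leq\const\eta^3$, then flight $j$ of the second string is clear, with clearance at least $\eta/2$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:Q}, $Q^-_{j+1}-Q^-_j\geq\const E_j$, and (i) follows by summing. Hence on each side of $j$ there is $i$ with $E_i\leq\Const/N$, so $|Q_{i+1}^-|\leq\Const N^{-1/2}$. Since $Q^-$ is monotone, this gives (ii).

If $\lambda_i\geq\eta$, then $Q_{i+1}^--Q_i^-\geq c|Q_i^+|$ with $c=c(\eta)>0$. As $Q_i^-\leq Q_i^+\leq Q_{i+1}^-$, we get $Q_{i+1}^-\geq(1+c)Q_i^-$ if $Q_i^-\geq0$, and $|Q_i^-|\geq(1+c)|Q_{i+1}^-|$ if $Q_{i+1}^-\leq0$. Thus $Q_{j+1}^-$ and $-Q_j^-$ are at most $2D(1+c)^{-k}$, proving (iii).

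In (iv) we have $\lambda_j,\lambda_{j+1}\geq\const\eta$. So the second string is also reflected at $j$ and $j+1$, and its positions and directions there differ from those of the first by a small multiple of $\eta$.
\end{proof}

By compactness, each bi-infinite code has a string. By (ii), a regular bi-infinite trajectory is the only string with its code.

For $a>0$, let $W_n(a)=\sum e^{-a\ell(w)}$, summed over the admissible words with $n$ letters. This is finite and submultiplicative. Hence $\bar P(a)=\lim\frac1n\ln W_n(a)$ is finite, convex and strictly decreasing. Let $\bar h<\infty$ be the abscissa of convergence of $\sum_nW_n(a)$.

\begin{lem}\label{lem:entropy}
We have $0<h\leq\bar h$. Consequently $\bar P(\bar h)=0$ and $W_n(\bar h)\geq1$.
\end{lem}
\begin{proof}
By (B1), $h>0$. For the upper bound we argue as in \cite{BFK}. Since $\phi_t$ is continuous, it suffices to consider trajectories without tangencies. Lift a segment of duration $T$ so that it starts in the unit square. Record the obstacles it hits, and its two endpoints up to $\ve$. For $a>\bar h$ there are at most $C_\ve T^4e^{aT}$ records. Glue copies of the plane consecutively along the recorded obstacles. The result is a CAT(0) space, by Reshetnyak's theorem, and the segments lift to geodesics. By convexity of the distance, segments with the same record have $\ve$-close positions at all times. A phase point is determined, continuously, by the positions over a unit time interval. Hence $h\leq a$.
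\end{proof}

\section{Tangencies}\label{sec:tangencies}

A word has \emph{radius} $d$ if it has $2d+1$ letters. An admissible word of radius $d$ is \emph{critical} if some limit of regular trajectories with that code has a middle flight which is not clear. It is \emph{bad} if it is critical or if its middle letter has size larger than $d$. Central subwords of a bad word are bad. We want to show that bad words are rare. The reason is that the tangent lines form a curve, along which the future essentially determines the past.

A \emph{front} is the family of rays which leave an obstacle at a fixed angle $\psi\in[0,\pi]$ with the tangent, or which leave its $\ve$-neighbourhood, $\ve\leq\tmin/2$, at a fixed angle $\psi\in\{0,\pi\}$. For two rays $(x,v)$, $(x',v')$ of a front,
\begin{equation}\label{eq:front}
\langle\Delta x,\Delta v\rangle\geq-\Const|\Delta v|^3 .
\end{equation}
Indeed, if their parameters are $\vt\pm s$, $0\leq s\leq\pi/2$, then $|\Delta v|=2\sin s$, and the left hand side equals $2\sin s\int_{-s}^{s}\sin(\psi+t)R(\vt+t)\,dt$, where $R$ is the radius of curvature of the curve.

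\begin{lem}\label{lem:fronts}
Fix two fronts and a finite, possibly empty, sequence of obstacles. Consider the billiard trajectories, with tangencies allowed, which start with a ray of the first front, are strings through these obstacles, end with a reversed ray of the second front, and have all segments of length at least $\tmin/2$. If the first directions of two of them are $\const$-close, and so are the last, then they coincide. In particular, there are at most $\Const$ of them.
\end{lem}
\begin{proof}
Let $s$ be the larger of the two differences of directions. By \eqref{eq:Q}, $Q$ increases by at least $\tmin s^2/2$ from the start to the end. By \eqref{eq:front}, it increases by at most $\Const s^3$. So $s=0$ or $s\geq\const$.
\end{proof}

\begin{prop}\label{prop:bad}
There are $a_0<\bar h$ and $c_0>0$ such that the sum of $e^{-a_0\ell(w)}$ over the bad words of radius $d$ is at most $\Const e^{-c_0d}$.
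\end{prop}
\begin{proof}
Let $d\geq1$ and $a>0$. The words with middle letter of size larger than $d$ have total weight at most $\Const W_d(a)^2e^{-ad/2}$. For the others, fix the middle letter $(O_0,O_1)$, an obstacle $O$ to which the middle flight of a limit trajectory is tangent, and the side of the tangency. There are $\cO(d^3)$ choices.

For a flight from $O_0$ to $O_1$ close to such a tangency, define a number $\ve$ and a marked point. If $O\in\{O_0,O_1\}$, they are the angle with $\partial O$ and the collision point. Otherwise they are the distance from $O$ and the point closest to $O$. The oriented lines with a given small value of $\ve$ form a closed curve $F_\ve$. The marked point splits a trajectory into a future and a reversed past. As the middle flight moves in $F_\ve$, each of the two starts with a ray of a fixed front.

\emph{Step 1.} Let $w$ be a critical word of the fixed type. We claim that all small $\ve>0$ are attained by regular trajectories with code $w$. The attained values form an open set which accumulates at $0$. So it suffices to show that this set has finitely many small positive boundary points. Such a point $\ve_*$ is attained by a limit trajectory $y$ which is not regular.

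Suppose that $y$ has just one tangency. Parametrise the nearby trajectories by their line at that place. Those on one side of the arc of tangent lines form an open half disc of regular trajectories with code $w$, and $\ve$ is continuous on its closure. By Lemma \ref{lem:fronts}, applied between the marked point and the tangency, $\ve$ is injective on the arc near $y$. So it takes values above and below $\ve_*$ on the arc, and hence on the open half disc. By connectedness it takes the value $\ve_*$ there, a contradiction. Thus $y$ has two tangencies. By Lemma \ref{lem:fronts}, applied between them, there are finitely many such $y$ with code $w$. The claim follows.

\emph{Step 2.} Take a finite family of critical words of the fixed type, and an $\ve$ attained by all of them. Let $w_-$ and $w_+$ be the first and the last $d$ letters of $w$. Let $I(w_\pm)\subset F_\ve$ be the open set where the future, respectively the past, of the marked point is regular and has the prescribed code. At a boundary point of $I(w_\pm)$ there is a tangency, and there are at most $\Const\ell(w_\pm)$ choices for the flight and the obstacle involved. By Lemma \ref{lem:fronts},
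\[
\#\partial I(w_\pm)\leq\Const\ell(w_\pm).
\]
The sets $I(w_-)\cap I(w_+)$ are nonempty proper open subsets of $F_\ve$, and they are disjoint for distinct $w$. Assign to $w$ the left endpoint of a component of its set. This assignment is injective, and the point lies in $\partial I(w_-)$ or in $\partial I(w_+)$. Since $\ell(w)\geq\ell(w_\pm)+\tmin d$, the family has weight at most
\[
\Const e^{-a\tmin d}\sum_{u}\ell(u)e^{-a\ell(u)}\leq C_{a,a'}\, e^{-a\tmin d}\,W_d(a'),\qquad 0<a'<a,
\]
where $u$ ranges over the admissible words with $d$ letters. As $\bar P(\bar h)=0$, it remains to take $a'<a=a_0<\bar h$ close to $\bar h$.
\end{proof}

\section{Coding}\label{sec:coding}

We now build a Markov structure. It plays the role of a Young tower \cite{Yo}, but the return times are defined combinatorially.

Let $m\geq1$. A position $t$ in an admissible word, or in the code of a regular trajectory, is an \emph{$m$-cut} if no bad subword contains the block of letters $[t-m,t+m]$. An $m$-cut is an $m'$-cut for all $m'\geq m$.

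\begin{lem}\label{lem:rare}
There are $\sigma<\bar h$ and $m_0$ such that, for $m\geq m_0$ and each $K$, the sum of $e^{-\sigma\ell(w)}$ over the admissible words with no $m$-cut outside their first and last $K$ letters is finite. So is the sum of $e^{-\sigma\ell(\gamma)}$ over the prime regular periodic orbits with no $m$-cut.
\end{lem}
\begin{proof}
Call an admissible word with $n$ letters \emph{rare} if it has disjoint bad subwords, of radii $d_i\geq m_0$, which cover at least $n/8$ letters. Then $\sum d_i\geq n/24$. Choose $\sigma\in(a_0,\bar h)$ with $\bar P(\sigma)<c_0/100$. For given positions and radii, \eqref{eq:add} and Proposition \ref{prop:bad} bound the weight of these words by
\[
\Const e^{c_0n/100}\prod_i\Const e^{-c_0d_i}\leq \Const e^{c_0n/100-c_0n/48}\prod_i\Const e^{-c_0d_i/2}.
\]
The sum of the last product over all positions and radii is at most $(1+\Const e^{-c_0m_0/2})^n\leq e^{c_0n/100}$, for $m_0$ large. So the rare words have finite total weight. The same holds for the words with a bounded number of letters.

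From a cover of an interval by intervals one can extract a disjoint family covering half of it. Hence all long words of the first kind are rare. Next, take a periodic code with no cut and with a large period $n$. If it has a bad subword of radius at least $n/8$, shrink this to radius $\lceil n/8\rceil$ and choose a period containing it. Otherwise choose any period; it contains all the bad subwords which meet its middle third. In both cases the period is a rare word $w$. It determines $\gamma$, and $\ell(w)\leq\ell(\gamma)$.
\end{proof}

Fix $m\geq m_0$ and let $t$ be a cut with at least $7m$ letters on each side. The letters within $3m$ of $t$ have size at most $4m$, since the subwords of radius $4m$ around them are not bad. So, for $|j-t|\leq m$, the subword of radius $2m$ around $j$ belongs to a finite set of non-critical words. Therefore the flights $t-m,\dots,t+m$ of a regular trajectory with this code have clearance at least some $\eta=\eta(m)>0$. The same argument shows that
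\begin{equation}\label{eq:nearcut}
\parbox{.85\textwidth}{in a bi-infinite regular trajectory, the clearance and the length of a flight are bounded, below and above respectively, in terms of its distance from a cut.}
\end{equation}
By Lemma \ref{lem:compare}(ii),(iv), we can choose $N=N(m)\geq7m$ such that, if the cut $t$ has $N$ letters on each side, then for \emph{every} string with the same letters in $[t-N,t+N]$ the flights $t-m,\dots,t+m$ have clearance at least $\eta/2$.

Define a directed graph $G_m$. Its vertices are the admissible words of radius $N$ with all letters of size at most $N+m$; there are finitely many. An edge is an admissible word, with letters indexed by $[-N,n+N]$ for some $n\geq1$, in which $0$ and $n$ are consecutive cuts and the subwords of radius $N$ around $0$ and $n$ are vertices. It goes from the first of these to the second. Its \emph{core} consists of the letters $0,\dots,n-1$. The core of a path is the concatenation of the cores of its edges.

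\begin{lem}\label{lem:glue}
Each bi-infinite path in $G_m$ is the code of a regular trajectory, whose cuts are exactly the junctions of the edges. Conversely, a regular trajectory whose cuts are unbounded in both directions comes from a path.
\end{lem}
\begin{proof}
We first show that, for each string whose code is an edge, the flights $-m,\dots,n+m$ are clear. Let $U$ be the set of pairs of endpoints for which some string has this property. It is nonempty, as edges are admissible. The flights within $m$ of $0$ or $n$ are always clear, by the choice of $N$. By Lemma \ref{lem:compare}(i),(iv), $U$ is open and all strings with endpoints in $U$ have the property. Now take a limit of such strings, and $0\leq j\leq n$. The subword of radius $\min\{j,n-j\}+m$ around $j$ lies in $[-m,n+m]$ and contains the block of a cut. So it is not critical, and flight $j$ of the limit is clear. Thus $U$ is closed. As a product of two obstacles is connected, $U$ contains all pairs. This proves that paths give regular trajectories.

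Suppose that a bad subword, centred in the core of some edge, contains the block of a junction. Shrink it until it just contains the block of the nearest junction. It is still bad and lies in that edge, which is impossible. So the junctions are cuts. The other positions are not cuts already within their edge.

Conversely, let $t<t'$ be consecutive cuts. A bad subword containing the block of a position between them contains neither the block of $t$ nor that of $t'$, so it lies in $[t-m,t'+m]$. The letters within $N$ of a cut have size at most $N+m$. Hence the letters $[t-N,t'+N]$ form an edge.
\end{proof}

The last paragraph also applies to finite words, for cuts at distance at least $2N+m$ from the ends.

\begin{lem}\label{lem:hetero}
Regular periodic orbits are dense in the phase space. Given two of them, $\gamma$ and $\gamma'$, there is a regular trajectory asymptotic to $\gamma$ in the past and to $\gamma'$ in the future.
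\end{lem}
\begin{proof}
For a regular trajectory, let $d_j$ be the supremum of the radii of the bad subwords centred at $j$, or $0$ if there are none. Then $t$ is an $m$-cut if and only if $d_j<|j-t|+m$ for all $j$. By Lemma \ref{lem:compare}(ii),(iv), $d_j$ is bounded in terms of the clearance and the length of flight $j$.

The flights with clearance less than $\ve$ have Liouville measure $\cO(\ve)$. So, along almost every trajectory $y$, flight $j$ has clearance at least $j^{-2}$ for large $|j|$. By the ergodic theorem, $\tau_j=o(|j|)$, and the indices with $\lambda_i\geq1$ have a positive frequency. Lemma \ref{lem:compare}(iii),(iv) then gives $d_j(y)=o(|j|)$. Hence, for each large $m$, there is a vertex $o$ of $G_m$ which occurs at a cut with positive probability. By (B1), a typical $y$ has such cuts at arbitrarily large positive and negative times. Closing up its path between two of them gives periodic orbits which converge to $y$.

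By (B1) and (B2), the code of a typical $y$ eventually agrees, in the future, with that of a regular trajectory $y_1$ in the unstable manifold of $\gamma$. Then $d_j(y_1)=d_j(y)$ for large $j$, and $d_j(y_1)$ is bounded for the remaining $j$. So all late cuts of $y$ are cuts of $y_1$. Moreover, if $m$ is large in terms of $\gamma$, all sufficiently early positions of $y_1$ are cuts. Thus $G_m$ contains a path from $\gamma$ to $o$. Symmetrically, it contains a path from $o$ to $\gamma'$. Lemmata \ref{lem:glue} and \ref{lem:compare}(ii) conclude the proof.
\end{proof}

We collect what will be needed later. The \emph{phase point} of a trajectory at its $j$-th collision is $(x_j,v_j)$, modulo $\bZ^2$.

\begin{prop}\label{prop:coding}
We have $\bar h=h$. Moreover, there are $\sigma\in(0,h)$, $\theta\in(0,1)$, $N\in\bN$ and a countable set $A$ of words, called \emph{symbols}, with the following properties.
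\begin{enumerate}[\rm(i)]
\item Each sequence in $A^\bZ$ is the code of a regular trajectory, and the code determines the junctions between the symbols. The prime regular periodic orbits not obtained in this way satisfy $\sum e^{-\sigma\ell(\gamma)}<\infty$.
\item $\sum_{\alpha\in A}e^{-\sigma\ell(\alpha)}<\infty$, and $\sum_n\sum_{w\in A^n}e^{-a\ell(w)}$ has abscissa of convergence $h$. For finite $A_0\uparrow A$, the corresponding abscissae tend to $h$.
\item A string with code in $A^n$ is regular along each symbol, except possibly the first and last $N+1$. Its clearance there is bounded below in terms of the symbol only, and $\lambda_j\geq\const$ at the junctions.
\item For all concatenations of symbols $u,w$, and $v\in A^q$,
\[
|\ell(uvw)-\ell(uv)-\ell(vw)+\ell(v)|\leq\Const\theta^q .
\]
\item If $\alpha\neq\alpha'$, then the phase points, in the trajectories of {\rm(i)}, at junctions followed by $\alpha$ are at a positive distance from those at junctions followed by $\alpha'$.
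\end{enumerate}
\end{prop}
\begin{proof}
We weight a path by $e^{-a\ell}$ of its core. By Lemma \ref{lem:rare}, the edges of $G_m$ have finite total weight at $a=\sigma$. Split each admissible word at its first and last $m_0$-cuts which are far enough from the ends. Since $\sum_nW_n(\bar h)=\infty$, Lemma \ref{lem:rare} shows that the paths of $G_{m_0}$ have infinite total weight at $\bar h$. There are finitely many vertices, so the same is true of the paths in some irreducible component. Closing these paths up, we see that the periodic orbits with an $m_0$-cut satisfy $\sum e^{-a\ell(\gamma)}=\infty$ for all $a<\bar h$.

Choose one periodic orbit in each component of $G_{m_0}$, and connect them to each other by Lemma \ref{lem:hetero}. Along these finitely many trajectories the $d_j$ are bounded. Fix $m\geq m_0$ so large that all their positions are $m$-cuts. Then the chosen orbits lie in one component $\cK$ of $G_m$. Any other periodic orbit with an $m_0$-cut is connected, in both directions, to a chosen one by a path of $G_{m_0}$. As $m_0$-cuts are $m$-cuts, it lies in $\cK$ too.

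Fix a vertex $o$ of $\cK$. Distinct paths of $\cK$ give distinct admissible words. So, by continuity in $a$ of the growth rate, the paths with $n$ edges have weight at most $e^{o(n)}$ at $\bar h$. Let $Y_n(a)$ be the weight of those which avoid $o$. At any $\lfloor\ve n\rfloor$ times of such a path we can insert a closed path, fixed for each vertex, which visits $o$ once. This increases $\ell$ and the number of edges by at most $\Const\ve n$, and each resulting path is obtained at most $\Const^{\ve n}$ times. Hence
\[
\binom{n}{\lfloor\ve n\rfloor}e^{-\Const\ve n}\,Y_n(\bar h)\leq e^{o(n)} .
\]
Taking $\ve$ small, $Y_n(\bar h)$ decays exponentially. By convexity, so does $Y_n(\sigma)$, after moving $\sigma$ closer to $\bar h$.

Let $A$ be the set of cores of the first return loops at $o$. We have proved (i) and the first sentence of (ii), with $\bar h$ in place of $h$. If $\sigma<a<\bar h$, there are $n$ and a finite $A_0$ with $\sum_{w\in A_0^n}e^{-a\ell(w)}>e^{aD}$. By \eqref{eq:add}, the abscissa for $A_0$ is then at least $a$. This abscissa is the entropy of the flow on the compact set coded by $A_0^\bZ$. So $h\geq\bar h$, and (ii) holds.

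Item (iii) follows from the first part of the proof of Lemma \ref{lem:glue}, the compactness of the set of strings with a given code, and the choice of $N$. For bounded $q$, (iv) follows from \eqref{eq:add}. For large $q$, by (iii) and Lemma \ref{lem:compare}(iii), the four shortest strings pass within $\Const\theta^q$ of each other at the middle junction of $v$. Exchanging their halves there gives (iv).

As for (v), put the junction at $0$, and let $\alpha,\alpha'$ have $t\leq t'$ letters. Suppose that the two codes agree on $[-N,t'+N]$. If $t$ were not a cut of the second code, a bad subword in $[-m,t'+m]$ would show that it is not a cut of the first. So $t$ is a return to $o$ for both, and $\alpha=\alpha'$. Hence the codes differ in $[0,t'+N]$, and (v) follows from \eqref{eq:nearcut}.
\end{proof}

\section{The zeta function}\label{sec:zeta}

For $x=(\alpha_0,\alpha_1,\dots)\in A^\bN$ define
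\[
\fr^{(k)}(x)=\ell(\alpha_0\cdots\alpha_k)-\ell(\alpha_1\cdots\alpha_k)\;;\qquad\fr=\lim_{k\to\infty}\fr^{(k)} .
\]
By Proposition \ref{prop:coding}(iv), $|\fr-\fr^{(k)}|\leq\Const\theta^k$. Let $\fr_n$ denote the Birkhoff sums under the shift $S$. Then $0\leq\fr_n(wx)-\ell(w)\leq D$ for $w\in A^n$. If $S^nx=x$, then $\fr_n(x)$ is the length of the corresponding closed orbit. Hence, by Proposition \ref{prop:coding}(i), $\zeta$ is the product of
\[
\zeta_A(z)=\exp\sum_{n\geq1}\frac{Z_n(z)}n\;;\qquad Z_n(z)=\sum_{S^nx=x}e^{-z\fr_n(x)},
\]
and of a factor which, together with its inverse, is analytic and bounded for $a>\sigma$.

Let $P(a)$ be the pressure of $-a\fr$. By \eqref{eq:add}, $\sum_{w\in A^n}e^{-a\ell(w)}\leq\Const e^{nP(a)}$. Also $P(h)=0$. Increasing $\sigma$, we may assume that $\theta^{1/2}e^{P(\sigma)}<1$. The transfer operator
\[
\cL_zF(x)=\sum_{\alpha\in A}e^{-z\fr(\alpha x)}F(\alpha x)
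\]
acts on the bounded functions with finite Lipschitz constant $|F|_\theta$, where sequences with exactly $j$ initial symbols in common are at distance $\theta^j$. It depends analytically on $z$ for $a>\sigma$, and the usual computation gives, for $\sigma<a\leq h+2$,
\begin{equation}\label{eq:LY}
\begin{split}
&\|\cL_z^nF\|_\infty\leq\Const e^{nP(a)}\|F\|_\infty\\
&|\cL_z^nF|_\theta\leq\Const e^{nP(a)}\big(|z|\,\|F\|_\infty+\theta^n|F|_\theta\big).
\end{split}
\end{equation}
For real $a$, the Ruelle--Perron--Frobenius theorem \cite[Chapter 2]{MU} says that $e^{P(a)}$ is a simple eigenvalue of $\cL_a$, and that the rest of the spectrum lies in a smaller disc. The eigenfunction $F_a$ is bounded away from zero, and we normalise the eigenmeasure $\mu_a$ by $\mu_a(F_a)=1$.

\begin{lem}\label{lem:ruelle}
The series $\sum_nZ_n(z)/n$ converges locally uniformly on the set where $a>\sigma$ and $\cL_z$ has spectral radius less than one. Also, $\ln\zeta_A(a)\sim-\ln(a-h)$ as $a\downarrow h$.
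\end{lem}
\begin{proof}
We use Ruelle's telescoping argument \cite{Ru2}. For $w\in A^k$, let $1_w$ be the indicator of its cylinder and $x_w=www\cdots$, with $x_w$ arbitrary if $k=0$. Set $Z_{n,k}=\sum_{w\in A^k}(\cL_z^n1_w)(x_w)$, so that $Z_{n,n}=Z_n(z)$ and $|Z_{n,0}|\leq\|\cL_z^n\|$. We have $\|\cL_z^k1_w\|\leq\Const|z|e^{-a\ell(w)}$, and deleting the last symbol of $w$ moves $x_w$ by at most $\theta^{k-1}$. Hence
\[
|Z_{n,k}-Z_{n,k-1}|\leq\Const|z|\big(\theta e^{P(a)}\big)^k\|\cL_z^{n-k}\| ,
\]
which gives the first claim. For real $z=a$ it also gives $|Z_n-Z_{n,k}|\leq\Const\theta^ke^{nP(a)}$, while
\[
\lim_{n\to\infty}e^{-nP(a)}Z_{n,k}=\sum_{w\in A^k}F_a(x_w)\mu_a(1_w)=1+\cO(\theta^k).
\]
So $e^{-nP(a)}Z_n(a)\to1$, uniformly for $a$ near $h$. As $P'(h)<0$, the second claim follows.
\end{proof}

\begin{lem}\label{lem:order}
The function $1/\zeta_A$ is analytic for $a>\sigma$, and $\ln|1/\zeta_A(z)|\leq\Const(2+|b|)^{\Const}$ there.
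\end{lem}
\begin{proof}
It suffices to work in the box $\sigma<a<h+2$, $|b|<B$, with $B\geq2$. By Vitali's theorem we may replace $A$ by a finite subset, provided that the bounds do not depend on it. Let $K=\lceil C_1\ln B\rceil$ and write $e^{-z\fr}=\sum_{k\geq K}\vf_k$, where
\[
\vf_K=e^{-z\fr^{(K)}}\;;\qquad\vf_k=e^{-z\fr^{(k)}}-e^{-z\fr^{(k-1)}},\quad k>K .
\]
Then $\vf_k$ depends only on $\alpha_0,\dots,\alpha_k$, and $|\vf_k|\leq\ve_ke^{-a\fr}$ with $\ve_K=1+\Const\theta^K$ and $\ve_k=\Const B\theta^k$ for $k>K$. Choose $\kappa>1$ with $\kappa\theta^{1/2}e^{P(\sigma)}<1$ and $\kappa e^{P(h+1)}<1$. For $C_1$ large,
\begin{equation}\label{eq:polymer}
\sum_{k\geq K}\ve_k\theta^{-(k-K)/2}\leq\kappa .
\end{equation}

Expand $Z_n(z)$ as a sum of products $\prod_i\vf_{k_i}(S^ix)$, with $x$ and $(k_i)$ periodic of period $n$. Call $i$ a \emph{break} if $l+k_l<i+K$ for all $l<i$. The factors before a break interact with the later ones only through the $K$ symbols starting at $i$. The index $l$ prevents $k_l-K$ positions from being breaks. So a term with $q$ breaks has $\sum_i(k_i-K)\geq n-q$. By \eqref{eq:polymer}, the terms with no break contribute to $\sum_nZ_n/n$ an analytic function $H$ with $|H|\leq\Const$.

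For $u,u'\in A^K$, let $M(u',u)$ be the sum of $\prod_{i=0}^{n-1}\vf_{k_i}(S^ix)$ over $n\geq1$, over the $x\in A^{n+K}$ which start with $u$ and end with $u'$, and over the $(k_0,\dots,k_{n-1})$ for which $n$ is the first positive break. The terms with $q$ breaks contribute $\tr M^q/q$. For $a>h+1$ everything converges absolutely, so
\[
1/\zeta_A=e^{-H}\det(1-M).
\]
By \eqref{eq:polymer} again, $M$ is analytic in the whole box, and
\[
|\tr M^q|\leq\Const\sum_{n\geq q}e^{nP(\sigma)}\kappa^n\theta^{(n-q)/2}\leq\Const\theta^{-q/2}.
\]
The same bound, with $q=K$, holds for $\sum_ut_u$, where $t_u=\sup_{u'}|M^K(u',u)|$, because in this case $n\geq K$ and $u$ is among the first $n$ symbols. Conjugating $M^K$ by the diagonal matrix $(\sqrt{t_u})$ and using Schur's inequality, the eigenvalues $\mu_j$ of $M$ satisfy $\sum_j|\mu_j|^{2K}\leq(\sum_ut_u)^2\leq\Const\theta^{-K}$. Finally, the Weierstrass factor $(1-\mu)\exp\sum_{q<2K}\mu^q/q$ has modulus at most $\exp(3K|\mu|^{2K})$. Hence $\ln|\det(1-M)|\leq\Const K\theta^{-K}\leq\Const B^{\Const}$.
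\end{proof}

\section{Random tables}\label{sec:random}

The alphabet $A$ depends on the table in a way that we do not control. So we look for cancellations only among the symbols of a finite set $A_0$. The remaining symbols fill a small proportion of a typical word, and we take a union bound over all the words, admissible or not, which could stand in their place.

For the shortest string with code $w=(O_0,\dots,O_n)$, set $\nu_0=v_0$ and $\nu_n=-v_{n-1}$. These are outer normals too, so $Q_0^+\geq0\geq Q_n^-$ for two such strings. By \eqref{eq:Q}, the vectors $\nu_j=\lambda_j\bn(\vt_j)$, $0\leq j\leq n$, are uniquely determined, hence continuous in the table. If $p$ and $p+f$ are tables, then
\begin{equation}\label{eq:linear}
0\leq\ell_{p+f}(w)-\ell_p(w)+\sum_{j=0}^n\lambda_jf(\vt_j)\leq\frac{Cn\|f\|_{\cC^1}^2}{\tmin},
\end{equation}
where $\lambda_j,\vt_j,\tmin$ refer to $p$, and $C$ is absolute. Indeed, any polygon $(x_j')$ has length at least $\sum\langle v_j,x'_{j+1}-x'_j\rangle=-\sum\langle\nu_j,x_j'\rangle$, which gives the lower bound. For the upper bound, move $x_j$ by $(f\bn+f'\bn')(\vt_j)$ if $\lambda_j>0$, and to the nearest point of the new obstacle otherwise.

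We give the letter $(B_i,B_{i'}+\omega)$ the \emph{norm} $1+|\omega_1|+|\omega_2|$, and let $\|w\|$ be the sum of the norms of the letters of $w$. This does not depend on the table and, for each table, it is comparable to $\ell(w)$.

Let $A_0$ be a finite set of words. A \emph{template} $\ft$ of length $n$ is a sequence of $n$ entries, each of which is either a blank or a word (a \emph{fixed} entry). Its \emph{completions} are obtained by filling the blanks with elements of $A_0$; we consider only templates for which all these concatenations are defined. The template is \emph{$\ve$-light} if its fixed entries have total norm at most $\ve n$. For small $\ve$, there are at most $e^{Cn\ve\ln(1/\ve)}$ such templates, where $C$ depends only on $k_0$. Set
\[
\Sigma(\ft,z)=\sum_{w\text{ completion of }\ft}e^{-z\ell(w)} .
\]
For real $z=a$, the normalised terms define a probability on the completions. Let $g_n=\lceil n^{1/3}\rceil$ and $\delta_n=3\cdot2^{-g_n}$. A completion is \emph{close} to $Y\subset\bS$ if, in its shortest string, each $\vt_j$ with $\lambda_j\geq1/n$ is within $\delta_n$ of $Y$. We say that $\ft$ is \emph{$(a,c)$-diffuse} for a table if $\tmin\geq1/n$ and, for each $Y$ with at most $n^2$ points, the completions close to $Y$ have probability at most $e^{-cn}$.

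We need two lemmata. The first is deterministic.

\begin{lem}\label{lem:diffuse}
Fix a table and two distinct symbols $\alpha,\alpha'\in A$. There are $c,\ve_0>0$ with the following property. If $\{\alpha,\alpha'\}\subset A_0\subset A$ is finite and $n$ is large enough, then each $\ve_0$-light template of length $n$, with fixed entries in $A$, is $(a,c)$-diffuse for all $0<a\leq h+1$.
\end{lem}
\begin{proof}
By \eqref{eq:add}, replacing one entry of a completion by $\alpha$ or $\alpha'$ increases $\ell$ by at most a constant. So the conditional probability that a blank takes a given value, given any set of other entries, is at most some $\rho<1$. This $\rho$ does not depend on $A_0$. Let
\[
K=8/|\ln\rho|\;;\quad k=\lceil K\ln n\rceil\;;\quad\ve_0=\min\{1/8,1/(24K)\}.
\]
Divide the entries into blocks of $k$, and discard the first block, the last complete one and the remainder. Call a remaining block \emph{tame} if its fixed entries have total norm at most $4\ve_0k$. There are at least $n/(2k)$ tame blocks, and each contains at least $k/2$ blanks.

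We claim that, if two completions agree before a tame block and differ in it, then the parameters $\vt_j$, $\vt_j'$ of their shortest strings at the start of the block are more than $2\delta_n$ apart. Suppose not. The codes agree up to $j$ and $Q_0^+\geq0$, so \eqref{eq:Q} gives $\tmin|\Delta v_{j-1}|^2\leq Q_j^-\leq|\Delta x_j||\Delta v_{j-1}|$. Hence the phase points at $j$ are $\Const\delta_n$-close.

By Proposition \ref{prop:coding}(iii), both strings are billiard trajectories along the block. Follow them up to the first entry where they differ, which is a blank. Each common symbol of $A_0$ multiplies the distance $s$ between the phase points by at most $\Const$. Each flight of a fixed entry has length at most $\Const k$, and turns $s$ into at most $\Const\sqrt{ks}$.\footnote{The first point where a line meets a body of positive curvature is a $\frac12$-H\"older function of the line.} There are at most $4\ve_0k$ such flights. So at the end
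\[
\ln(1/s)\geq\const 2^{-4\ve_0k}n^{1/3}-\Const k\ln k\geq\const n^{1/6}-\Const k\ln k ,
\]
which tends to infinity with $n$. On the other hand, by Lemma \ref{lem:compare}(iii), these two phase points are $o(1)$-close to those of bi-infinite trajectories with the same symbols. As $A_0$ is finite, this contradicts Proposition \ref{prop:coding}(v), and the claim is proved.

At the start of a block, $\lambda_j\geq\const\geq1/n$. So, given the entries before a tame block, the completions close to $Y$ take at most $n^2$ values on that block. Their probability is thus at most $(n^2\rho^{k/2})^{n/(2k)}\leq\rho^{n/8}$.
\end{proof}

The second lemma does not involve the coding.

\begin{lem}\label{lem:moment}
Fix $p\in\cC^r(\bS)$, a finite set of words $A_0$, and $c,\beta>0$. Let $n$ be large enough, let $\ft$ be a $1$-light template of length $n$, and let $0<a\leq n$, $|b|\geq e^{\beta n}$. The probability that $p+\mathsf f$ is a table for which $\ft$ is $(a,c)$-diffuse and
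\begin{equation}\label{eq:nocancel}
|\Sigma(\ft,z)|>|b|^{-1/4}\,\Sigma(\ft,a)
\end{equation}
is at most $16|b|^{1/2}e^{-cn}$.
\end{lem}
\begin{proof}
Let $g=g_n$. Condition on all the coefficients in \eqref{eq:random} except $\xi=(\xi_{g,i})_i\in[0,1]^J$, $J\leq\Const2^g$, and let $\Omega\subset[0,1]^J$ be the event in question. Let $\varkappa=|b|^{-2/3}$, and let $\xi'$ have independent coordinates with a fixed smooth density supported in $[-1,1]$. Then
\[
|\Omega|=\int_{\bR^J}\operatorname{Prob}(y+\varkappa\xi'\in\Omega)\,dy ,
\]
and the integrand vanishes outside a cube of volume $(1+2\varkappa)^J\leq2$.

Fix $y$ such that $y+[-\varkappa,\varkappa]^J$ contains a point $\xi^0\in\Omega$. Let $\ell_0,\Sigma_0,\lambda_j,\vt_j$ refer to the table of $\xi^0$, and set
\[
G_i(w)=\mathsf a\,2^{-g^2}\sum_j\lambda_j\chi_{g,i}(\vt_j)\;;\qquad
\widetilde\Sigma(\xi)=\sum_we^{-z\ell_0(w)}e^{ib\langle G(w),\xi-\xi^0\rangle}.
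\]
The completions have fewer than $n^2$ vertices, and the tables in the box differ by $\cO(\varkappa)$ in $\cC^1$. By \eqref{eq:linear}, for each of them $\Sigma(\ft,z)-\widetilde\Sigma(\xi)$ and $\Sigma(\ft,a)-\Sigma_0(\ft,a)$ are $\cO(n^4|b|^{-1/3})\Sigma_0(\ft,a)$. Hence \eqref{eq:nocancel} implies $|\widetilde\Sigma(\xi)|>\frac12|b|^{-1/4}\Sigma_0(\ft,a)$.

Expand the mean of $|\widetilde\Sigma(y+\varkappa\xi')|^2$ as a sum over pairs $w,w'$. Let $Y$ be the set of the parameters $\vt_j$ of $w'$ with $\lambda_j>0$. If $w$ is not close to $Y$, then some $\chi_{g,i}$ vanishes on $Y$ and equals one at a collision of $w$ with $\lambda_j\geq1/n$. For this $i$,
\[
|b|\varkappa\,|G_i(w)-G_i(w')|\geq\mathsf a\,|b|^{1/3}2^{-g^2}/n\geq e^{\beta n/4}.
\]
The Fourier transform of the density decays faster than any power. So the mean of the oscillating factor of this pair is at most $e^{-cn}$ in modulus. The other pairs have relative weight at most $e^{-cn}$, since $\ft$ is diffuse for $\xi^0$. Thus the mean square is at most $2e^{-cn}\Sigma_0(\ft,a)^2$, and Chebyshev's inequality concludes the proof.
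\end{proof}

\begin{prop}\label{prop:random}
Let $p\in\cC^r(\bS)$. Almost surely, if $p+\mathsf f$ is a table, there are $\delta,b_0>0$ such that its operator $\cL_z$ has spectral radius less than one for $a\geq h-\delta$, $|b|\geq b_0$.
\end{prop}
\begin{proof}
Consider the countably many data $(A_0,c,\ve,\beta)$, where $A_0$ is a finite set of words, $c,\ve,\beta$ are positive rationals, $\beta\leq c/10$, and $\ve<1$ is so small that there are at most $e^{cn/4}$ $\ve$-light templates of length $n$. For each datum, apply Lemma \ref{lem:moment} to all these templates, and to the $\cO(ne^{3\beta n})$ points $z\in e^{-\beta n}(\bZ+i\bZ)$ with $0<a\leq n$, $e^{\beta n}\leq|b|\leq e^{\beta(n+2)}$. The total probability is summable in $n$. So almost surely, for each datum, none of these events occurs when $n$ is large. Fix such an $\mathsf f$, with $p+\mathsf f$ a table. From now on everything refers to this table.

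Take $c$ and $\ve\leq\ve_0$ as above and as in Lemma \ref{lem:diffuse}. Let $q=\lfloor\ve'n\rfloor$, with $\ve'$ and $A_0\subset A$ to be chosen. To $w\in A^n$ associate the template whose fixed entries are the first $q$ symbols of $w$, the last $q$, and all those not in $A_0$. The completions of these templates partition $A^n$. Call $w$ \emph{heavy} if its template is not $\ve$-light.

Choose $t>0$ with $\sum_\alpha e^{t\|\alpha\|-h\ell(\alpha)}<\infty$. For the invariant measure $F_h\mu_h$, the cylinder of $w$ has measure comparable to $e^{-h\ell(w)}$, and the conditional probability of a symbol $\alpha$, given the following ones, is at most $\Const e^{-h\ell(\alpha)}$. So, if $X$ is the total norm of the fixed entries, the mean of $e^{tX}$ is at most
\[
\Const^{2q}\Big(1+\Const\sum_{\alpha\notin A_0}e^{t\|\alpha\|-h\ell(\alpha)}\Big)^n\leq e^{t\ve n/2},
\]
once $A_0$ is large and $\ve'$ is small. By the Markov and Cauchy--Schwarz inequalities, for small $\delta$ and $a\geq h-\delta$,
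\begin{equation}\label{eq:heavy}
\sum_{w\text{ heavy}}e^{-a\ell(w)}\leq\Const e^{-t\ve n/4}e^{nP(h-2\delta)/2}.
\end{equation}

Choose $\beta<\min\{c/10,\ve'|\ln\theta|/3\}$. Given $z$ with $|a-h|\leq\delta$ and $|b|$ large, define $n$ by $e^{\beta n}\leq|b|<e^{\beta(n+1)}$, so that $\theta^q\leq|b|^{-2}$. The light templates are diffuse, by Lemma \ref{lem:diffuse}, and their completions have $\ell\leq\Const n$. Comparing $z$ with a nearby grid point, we obtain for all of them
\begin{equation}\label{eq:cancel}
|\Sigma(\ft,z)|\leq2|b|^{-1/4}\,\Sigma(\ft,a).
\end{equation}

Let $\|F\|_b:=\|F\|_\infty+|F|_\theta/|b|\leq1$ and $x\in A^\bN$. If $v$ consists of the last $q$ symbols of $w\in A^n$, then Proposition \ref{prop:coding}(iv) gives
\[
\fr_n(wx)=\ell(w)+[\fr_q(vx)-\ell(v)]+\cO(\theta^q).
\]
The bracket is bounded, and depends on $w$ only through its template. Up to $\cO(|b|\theta^q)$, the same holds for $F(wx)$. Grouping the terms of $\cL_z^nF(x)$ by template, \eqref{eq:heavy} and \eqref{eq:cancel} yield
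\[
\|\cL_z^nF\|_\infty\leq\Const\big(e^{-\beta n/4}+e^{-t\ve n/4}\big)e^{nP(h-2\delta)} .
\]
By \eqref{eq:LY}, it follows that
\[
\|\cL_z^{2n}F\|_b\leq\Const\big(e^{-\beta n/4}+e^{-t\ve n/4}+\theta^n\big)e^{2nP(h-2\delta)} .
\]
Since $P(h)=0$, this is at most $1/2$ for $\delta$ small and $|b|$ large. For $a>h$ the statement follows directly from \eqref{eq:LY}.
\end{proof}

\section{Generic tables}\label{sec:generic}

A regular periodic orbit is hyperbolic, so it depends differentiably on the table as long as it stays regular. We need a bound on its motion which does not depend on its period or its clearance.

\begin{lem}\label{lem:response}
Let $\gamma_t$ be a continuous family of regular periodic orbits of the tables $p+tf$, and let dots denote derivatives in $t$. Then $\dot\ell=-\sum_i\lambda_if(\vt_i)$, summed over a period. Moreover, for each $j$,
\[
\sum_{i\in\bZ}\varrho^{|i-j|}\big(\lambda_i\dot\vt_i^2+|\dot v_i|^2\big)\leq\Const\sum_{i\in\bZ}\varrho^{|i-j|}\big(f(\vt_i)^2+f'(\vt_i)^2\big),
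\]
where $\varrho<1$ and $\Const$ are locally uniform in the table and independent of the orbit and of $f$.
\end{lem}
\begin{proof}
We have $\dot x_i=f\bn+(R\dot\vt_i+f')\bn'$ and $\dot\ell=-\sum\langle\nu_i,\dot x_i\rangle$, whence the first formula. Call the two brackets in the statement $X_i^2$ and $e_i^2$, and let $q_i=\langle\dot x_i,\dot v_{i-1}\rangle$. As in \eqref{eq:Q},
\[
q_{i+1}-q_i=\tau_i|\dot v_i|^2+f\dot\lambda_i+\lambda_i\dot\vt_i(R\dot\vt_i+f')\geq\const X_i^2-\Const e_i(X_i+X_{i-1}).
\]
The component of $\bn'(\vt_i)$ orthogonal to $v_{i-1}$, or to $v_i$, has length $\lambda_i/2$. So the corresponding components of $\dot x_i$ are $\cO(X_i+e_i)$, and $|q_i|\leq\Const(X_i+e_i)X_{i-1}$. Multiply the inequality by $\varrho^{|i-j|}$ and sum by parts. The left hand side is then at most $\Const(1-\varrho)\sum_i\varrho^{|i-j|}(X_i^2+e_i^2)$. The result follows for $\varrho$ close to one.
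\end{proof}

The \emph{exponent} of a regular periodic orbit is the logarithm of the modulus of its unstable multiplier, divided by its length. The next lemma is close to the conjecture of Turaev and Rom-Kedar \cite{TR} that tables with a tangential periodic orbit are dense; see \cite{Os} for a partial result.

\begin{lem}\label{lem:exponent}
The tables which have regular periodic orbits of arbitrarily large exponent form a residual subset of $\cT$.
\end{lem}
\begin{proof}
Having an orbit with exponent larger than a given number is an open condition, so we prove density. Up to sign, the derivative along an orbit is a product of the matrices $\left(\begin{smallmatrix}1&\tau_j\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\4/(R\lambda_j)&1\end{smallmatrix}\right)$. Hence it suffices to find, in a given open set of tables, regular periodic orbits of bounded length with some $\lambda_j$ arbitrarily small. Let $N_0$ be large in terms of the constants in Lemma \ref{lem:response}.

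\emph{Step 1: a tangent trajectory.} Let $y(\vt)$ be the trajectory whose flight $0$ is tangent, with a fixed orientation, to $B_1$ at $\vt$, and let $\vt_j(\vt)$ be the parameters of its collisions. For all but countably many $\vt$, it has no other tangency (by Lemma \ref{lem:fronts}) and has infinitely many collisions in both directions (as it does whenever the slope is irrational). We want such a parameter $\vt_*$ with $\vt_j(\vt_*)\neq\vt_*$ for $|j|\leq N_0$.

Start with any non-exceptional $\bar\vt$, and suppose that $\vt_j(\bar\vt)=\bar\vt$ for some $|j|\leq N_0$. Increase $R(\bar\vt)$ slightly, by a perturbation supported near $\bar\vt$ which preserves $p(\bar\vt)$ and $p'(\bar\vt)$. This piece of $y(\bar\vt)$ does not change. We have $|d\vt_j/d\vt|=2J_j/(\lambda_jR(\bar\vt))$, where $J_j>0$ is the width of the front $y(\vt)$ at collision $j$. By the above matrices, $J_j$ does not increase with $R(\bar\vt)$. So we can arrange that $d\vt_j/d\vt\neq1$ at $\bar\vt$ for all such $j$. Then any non-exceptional $\vt_*\neq\bar\vt$ close to $\bar\vt$ will do. We keep the name $p$ for the new table.

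\emph{Step 2: a periodic orbit with a tangency.} Choose $s>0$ with $|\vt_j(\vt_*)-\vt_*|>2s$ for $|j|\leq N_0$. Choose $N_1>N_0$ with $(N_1/s)^2\varrho^{N_1}\leq\varrho^{N_0}$. Each of the arcs $\vt_*\pm[s,2s]$ contains an open arc of length $s/(2N_1+2)$ free of the points $\vt_j(\vt_*)$, $|j|\leq N_1$. Take a smooth $f:\bS\to[0,1]$, equal to one between these two arcs and to zero beyond them, with $f'$ supported in their middle thirds and $|f'|\leq CN_1/s$.

By Lemma \ref{lem:hetero}, there is a regular periodic orbit $\gamma_0$ whose flight $0$ is arbitrarily close to that of $y(\vt_*)$ and misses $B_1$. Continue it to $\gamma_t$ along $p+tf$, $t\geq 0$, for as long as it is regular. By Lemma \ref{lem:response}, there is $t_0>0$, independent of $\gamma_0$, such that for $t\leq t_0$ its collisions with $|j|\leq N_1$ stay close to those of $y(\vt_*)$, and in particular outside the support of $f'$. For such $t$ and $j=0$, the right hand side in Lemma \ref{lem:response} is $\cO(\varrho^{N_0})$, with a constant independent of $N_0$, $N_1$ and $s$. So both ends of flight $0$, and hence all its points, move transversally with speed at most $1/2$. Meanwhile the obstacle advances with speed one. Hence $\gamma_t$ ceases to be regular at some time $t_*$, which is as small as we like. Along a sequence $t\uparrow t_*$, it converges to a periodic string $\gamma_*$ with a tangency.

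\emph{Step 3: an almost tangential collision.} If some $\lambda_j$ vanishes for $\gamma_*$, we are done. Otherwise, all the tangencies of $\gamma_*$ are in the interior of flights. For each of these finitely many tangencies, insert the tangent obstacle into the periodic code, and minimise the length of the periodic polygons with the new code in the table $p+tf$. Let $\gamma_t'$ be the shortest among these minimisers. By Lemma \ref{lem:compare}(ii), $\gamma_*$ is the only minimiser for its own code, so $\gamma_t'\to\gamma_*$.

The polygon $\gamma_t'$ is bent at the new vertex. If not, it would be a string with the old code, hence equal to $\gamma_t$, which misses the inserted obstacle. Also, $\gamma_t'$ misses the obstacle at each of the other tangencies. If not, we could add a vertex there and remove the bent one, obtaining a strictly shorter competitor. So $\gamma_t'$ is regular for $t$ close to $t_*$, and $\lambda$ tends to zero at its new vertex.
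\end{proof}

\begin{prop}\label{prop:meagre}
The tables which satisfy \eqref{eq:count} for some $\delta>0$ form a meagre subset of $\cT$.
\end{prop}
\begin{proof}
Each such table belongs, for some rational $\delta>0$, to the set $\cG_\delta$ defined by $2\delta\leq h\leq1/\delta$ and
\begin{equation}\label{eq:uniform}
|\pi(T)-\li(e^{hT})|\leq e^{(h-\delta)T}\quad\text{for all }T\geq1/\delta .
\end{equation}
Suppose that $\cG_\delta$ is not meagre, and let $\ve\leq\delta$ be small in terms of $\delta$. Then there is a subset $\cG\subset\cG_\delta$, dense in a nonempty open set $U$, on which $h$ varies by at most $\ve$ and whose elements have the property in Lemma \ref{lem:exponent}. Fix $p\in\cG\cap U$ and let $h$ be its entropy. For some finite $r_0\geq3$, $U$ contains $p+f$ for all smooth $f$ with small $\cC^{r_0}$ norm. We shall find in $U$ a table with too many orbits of almost equal length.

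\emph{Step 1: the orbits.} By Proposition \ref{prop:coding}(ii), there is a finite $A_0\subset A$ such that, for arbitrarily large $L$, there is a set $\cW$ of at least $e^{(h-\ve)L}$ concatenations of symbols of $A_0$, all with $\ell\leq L$ and the same number of letters. The flights of the trajectories coded by $A_0^\bZ$ have bounded length, and clearance at least some $2\eta_0>0$. The collision map is uniformly Lipschitz near the flights with these letters and clearance at least $\eta_0$. Hence there is $\Gamma>1$ such that, for large $L$, two trajectories which follow distinct words of $\cW$ with clearance at least $\eta_0$ start at phase points at least $e^{-(\Gamma-1)L}$ apart. Set
\[
k=\lceil(r_0+2)\Gamma/\ve\rceil\;;\quad\varsigma=e^{-\Gamma L}\;;\quad\omega=e^{-\delta kL}\leq\varsigma^2 .
\]

Now choose a regular periodic orbit $\gamma$ of $p$ with exponent larger than $3\delta k/\ve$. Let $u$ be a period of its code, and fix $\alpha\in A_0$. By Lemma \ref{lem:hetero}, there are words $u_1,u_2$ such that $u^\infty u_1\alpha^\infty$ and $\alpha^\infty u_2u^\infty$ are codes of regular trajectories. Let $n=\lfloor\ve L/(2\ell(\gamma))\rfloor$ and
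\[
\hat w=u^nu_1\,w\,u_2u^n,\qquad w\in\cW .
\]
Include many copies of $\alpha$ and $u$ in $u_1$ and $u_2$, their number being independent of $L$. Then, around each letter, a bi-infinite concatenation of words $\hat w$ agrees for a long time with the code of $\gamma$, of one of the two connecting trajectories, or of a trajectory of $A_0^\bZ$. By Lemma \ref{lem:compare}(ii),(iv), it is the code of a regular trajectory with clearance at least $\const$, and at least $\eta_0$ along the words $w$. Only finitely many subwords are involved in this argument, so the regularity and the bound $\const$ persist in a $\cC^{r_0}$ neighbourhood of $p$ which is independent of $L$.

Around a junction between two words $\hat w$, such a trajectory follows $\gamma$ for $n$ periods in both directions. By the choice of the exponent, for $L$ large, its vertex at the junction is within $\Const e^{-3\delta kL/2}\leq\omega$ of that of $\gamma$. This too holds in a fixed neighbourhood of $p$. Let $\gamma(w_1,\dots,w_k)$ be the closed orbit with period $\hat w_1\cdots\hat w_k$, and $\gamma(w)$ the one with period $\hat w$. Since strings minimise length,
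\begin{equation}\label{eq:additive}
\Big|\ell(\gamma(w_1,\dots,w_k))-\sum_{i=1}^k\ell(\gamma(w_i))\Big|\leq4k\omega .
\end{equation}

\emph{Step 2: the perturbation.} In the table $p$, let $\vt_w$ be the parameter of the collision of $\gamma(w)$ at which $w$ begins. Compare $\gamma(w)$ and $\gamma(w')$ from the junction up to this collision, say $j$. At the junction $|Q^+|\leq4\omega$, so \eqref{eq:Q} gives $|\Delta v_{j-1}|\leq\Const(|\Delta x_j|+\sqrt\omega)$. By the definition of $\Gamma$, the points $\vt_w$ are therefore $10\varsigma$-separated.

Join $w\neq w'$ if one of the two orbits has a collision within $4\varsigma$ of the marked parameter of the other. Each collision is that close to at most one $\vt_w$. So this graph has at most $\Const L\,\#\cW$ edges. By Tur\'an's theorem it has an independent set $\cW'$ with $\#\cW'\geq\const\#\cW/L$. Consider
\[
f(\vt)=\sum_{w\in\cW'}t_w\,\chi\big((\vt-\vt_w)/\varsigma\big),\qquad0\leq t_w\leq\varsigma^{r_0+1}.
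\]
Then $\|f\|_{\cC^{r_0}}\leq\Const\varsigma$, so $p+f\in U$. By Lemma \ref{lem:response}, the collisions of the orbits $\gamma(w)$ move by $\cO(\varsigma^3)$. Hence, for $w\in\cW'$, the length of $\gamma(w)$ depends only on $t_w$, with derivative at most $-\const$. We can thus choose the $t_w$ so that
\begin{equation}\label{eq:lattice}
\ell(\gamma(w))\in\varsigma^{r_0+2}\bZ\quad\text{for all }w\in\cW' .
\end{equation}

\emph{Step 3: the contradiction.} In the table $p+f$, consider the orbits $\gamma(w_1,\dots,w_k)$ with $w_i\in\cW'$. They need not be prime. Each arises from at most $\Const L$ tuples, and has length less than $T-1$, where $T=(1+2\ve)kL$. By \eqref{eq:additive} and \eqref{eq:lattice}, their lengths lie in at most $\Const Le^{\ve kL}$ open intervals of length $9k\omega$. For $L$ large, one of these intervals contains the lengths of at least $e^{(h-3\ve)kL}$ regular closed orbits.

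This is an open condition, so it holds for some table in $\cG$, with entropy $h'\leq h+\ve$. By \eqref{eq:uniform}, for that table the interval contains the lengths of at most $\Const(\omega e^{h'T}+e^{(h'-\delta)T})$ prime orbits, and of at most $\Const Te^{h'T/2}$ non-prime ones. As $h'/2\leq h'-\delta$, letting $L\to\infty$ gives
\[
h-3\ve\leq(h+\ve)(1+2\ve)-\delta .
\]
Since $h\leq1/\delta$, this is false for $\ve$ small in terms of $\delta$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:order}, $1/\zeta$ is analytic for $a>\sigma$. By Lemma \ref{lem:ruelle}, it has a simple zero at $h$. Suppose that \eqref{eq:gap} holds. The bound in Lemma \ref{lem:order} and the Borel--Carath\'eodory inequality give $|\zeta'/\zeta|\leq\Const|b|^{\Const}$ for large $|b|$ in a narrower strip. The classical contour shift then yields \eqref{eq:count}, exactly as in \cite{PS}. Conversely, \eqref{eq:count} and an integration by parts show that $\zeta'(z)/\zeta(z)+(z-h)^{-1}$ is analytic for $a>\max\{h-\delta,h/2\}$. This proves (a).

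Next, if $h+ib$ is a pole, so is $h+ijb$ for each $j\in\bZ$. Indeed,
\[
\ln\frac{\zeta(a)}{|\zeta(a+ib)|}=\sum_\gamma\sum_{k\geq1}\frac{e^{-ak\ell(\gamma)}}k\big(1-\cos(kb\,\ell(\gamma))\big)
\]
is bounded as $a\downarrow h$ if and only if $h+ib$ is a pole, and $1-\cos jx\leq j^2(1-\cos x)$. Since the poles are discrete, \eqref{eq:gap} fails for all $\delta>0$ if and only if there are poles $z_j$ with $\Re(z_j)\to h$ and $|\Im(z_j)|\to\infty$.

By Proposition \ref{prop:random} and Lemma \ref{lem:ruelle}, almost surely there is no such sequence. This proves (b). Finally, (c) follows from Proposition \ref{prop:meagre} and (a), since $\pi(T)=\cO(e^{aT})$ for each $a>h$.
\end{proof}

\end{document}
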